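\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\bf\LARGE Absence of crystalline order for Gibbsian point processes with
quenched disorder in dimensions up to four}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Larkin predicted in 1970 that an arbitrarily weak random potential destroys
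the long-range positional order of a three-dimensional crystal. We prove this
for continuum particle systems in dimensions two, three and four, without any
elastic approximation. The disorder is a Gaussian field or a Poisson process
of impurities of random strength. For hard spheres and other hard-core
interactions, at every activity, almost surely no Gibbs measure has a Bragg
peak at a nonzero wave vector to which the disorder couples. In a box of side
$L$ the Bragg amplitudes decay at least as a power of $L$, or of $\log L$ in
dimension four, uniformly in the boundary condition. For Lennard-Jones
particles on a torus with Gaussian disorder we obtain the same rates down to
zero temperature.

\medskip\noindent
Key words: Gibbsian point processes, quenched disorder, Larkin instability,
Imry-Ma phenomenon, hard spheres, Bragg peaks, percolation.
\end{abstract}

\section{Introduction}

Two mechanisms are expected to prevent particles from forming a periodic
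arrangement at any temperature. The first is thermal motion in the plane.
N.~D.~Mermin \cite{M} showed that it rules out Bragg peaks, and J.~Fr\"ohlich
and C.-E.~Pfister \cite{FP} proved translation-invariance of the Gibbs measures
for smooth interactions. T.~Richthammer \cite{R} extended this to hard cores.
He used a slowly varying translation which is adapted to the configuration in
such a way that nearly touching particles move together.

The second mechanism is frozen disorder, and it should act in three
dimensions as well. A.~I.~Larkin \cite{L} considered an elastic lattice
exposed to weak random forces that are fixed in space, and found that it loses
its long-range order. The argument applies up to dimension four: a deformation
on scale $L$ costs elastic energy of order $L^{d-2}$ and gains pinning energy
of order $L^{d/2}$. This prediction is the basis of the theory of pinned vortex
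lattices and of other crystals in random media. In its present form the theory
says that positional order decays algebraically for $d=3$ (the Bragg glass, see
\cite{GL}) and as a power of the logarithm for $d=4$ (see \cite{CGL}).

The rigorous results concern lattice models. The analogous prediction of
Y.~Imry and S.-K.~Ma \cite{IM} for spins with a continuous internal symmetry
was proved by M.~Aizenman and J.~Wehr \cite{AW}. P.~Dario, M.~Harel and
R.~Peled \cite{DHP} added rates, namely a power of $L$ for $d\le3$ and a power
of $\log\log L$ for $d=4$. They also studied elastic surfaces under random
forces \cite{DHP2}. Lattice gases with hard constraints in a random field were
treated recently in \cite{ACHP} and \cite{JKK}. There the symmetry is discrete,
and order is shown to disappear in dimension two. To our knowledge Larkin's
prediction has not been proved for any system of interacting particles in
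$\R^3$. Such a system has no reference lattice and no displacement field, the
possible Bragg vectors form a continuum, and with a hard core a smooth
deformation can have infinite cost.

Here we prove the prediction for such systems. We shear the disorder, which
does not change its law, and let the particles follow by a deformed translation
in the spirit of \cite{R}. This gives a Bogoliubov inequality for the
susceptibility averaged over the disorder. Near a Bragg vector $k$ with
amplitude $m$, the susceptibility at $k+q$ is at least of order $m^2/|q|^2$.
Integration by parts in the disorder shows that the same susceptibility is
square integrable in $q$. For $d\le4$ this forces $m=0$.

Several ideas are borrowed. Moving the disorder along with the system is the
device of \cite{AW}, known in physics as statistical tilt symmetry
\cite{SVBO}. For Gaussian disorder our bound on the susceptibility is a form of
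the inequality of M.~Schwartz and A.~Soffer \cite{SS}. Boundary conditions are
controlled by a small field and convexity, as in \cite{AW,DHP}. The treatment
of singular interactions by subcritical clusters comes from \cite{ISV} and
\cite{R}. We replace the recursive construction of \cite{R} by an average over
an auxiliary percolation, which makes the transformation smooth.

Section \ref{secres} states the results, beginning with hard spheres. Section
\ref{secset} fixes the setting and lists three lemmas, which are proved in
Section \ref{secsetpf}. Section \ref{secmain} contains the main steps for
hard-core potentials, and Section \ref{secmainpf} the proofs of the lemmas used
there. Section \ref{seclj} deals with Lennard-Jones potentials.

\section{Result}\label{secres}

Let $d\in\{2,3,4\}$ and fix a real function $\ph\in C_c^\infty(\R^d)$,
$\ph\ne0$. A particle at $x$ has the random energy $-V(x)$, where
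\[
V(x):=\xi(\ph(x-\cdot))
\]
and the noise $\xi$ is of one of the following types.
\begin{enumerate}
\item[(G)] $\xi$ is Gaussian white noise.
\item[(P)] $\xi=\sum_y\omega_y\delta_y$, where the pairs $(y,\omega_y)$ form a
Poisson process on $\R^d\times\R$ with intensity $dy\,\nu(d\omega)$. The measure
$\nu$ is finite and has bounded support. On some interval $(0,\omega_0)$ it
has a density $\nu'$ which is bounded away from zero.
\end{enumerate}
Both $\ph$ and the total mass of $\nu$ may be arbitrarily small. We write $\PP$
and $\E$ for probability and expectation with respect to $\xi$. The disorder
couples to the wave vectors in
\[
\W:=\{k\ne0:\hat\ph(k)\ne0\},\qquad
\hat\ph(k):=\int\ph(x)e^{-ik\cdot x}dx .
\]
For example, $\W=\R^d\setminus\{0\}$ if $\ph(x)=e^{-|x|^2}(b*b)(x)$ with an even
bump function $b$. For an integer $L$ let $\La_L:=[-L/2,L/2)^d$. The amplitudes
and the diffraction pattern of a configuration $X$ in this box are
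\[
a_L(k):=L^{-d}\sum_{x\in X\cap\La_L}e^{ik\cdot x},\qquad
\sigma_L(dk):=L^d|a_L(k)|^2\,dk .
\]
We say that $X$ has a \emph{Bragg peak} at $k$ if
$\lim_{r\to0}\limsup_{L\to\infty}\sigma_L(B(k,r))>0$, where $B(k,r)$ denotes a
ball. We begin with hard spheres, whose pair potential is $\infty$ for $|x|<1$
and $0$ otherwise.

\begin{thm}\label{thmhs}
Consider hard spheres with any activity $z>0$ and noise of type (G) or (P).
For $\PP$-almost every $\xi$, every Gibbs measure is concentrated on
configurations which have no Bragg peak in $\W$ and satisfy $a_L(k)\to0$ for
all $k\in\W$.
\end{thm}

This is a special case of a quantitative result for the following class of
potentials. The inverse temperature is absorbed in $U$ and $\ph$.

\begin{defi}\label{defreg}
An even measurable function $U:\R^d\to\R\cup\{\infty\}$ is a regular hard-core
potential if
\begin{enumerate}
\item[(i)] $U$ is bounded below and $U(x)=\infty$ for $|x|<1$,
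\item[(ii)] $U$ is $C^2$ outside a compact symmetric set
$K\supset\{U=\infty\}$ such that $K\setminus\{U=\infty\}$ has Lebesgue measure
zero,
\item[(iii)] $|U(x)|+|x||\nabla^2U(x)|=O(|x|^{-d-1-\epsilon_0})$ as
$|x|\to\infty$, for some $\epsilon_0>0$.
\end{enumerate}
\end{defi}

After a choice of the unit of length this includes square wells, square
shoulders, parallel hard cubes, and Yukawa or Lennard-Jones potentials with a
hard core of any size. Let $\kappa:=4$ in case (G) and $\kappa:=7$ in case (P),
and put
\[
\delta_L:=\Big(\frac{\log L}{L}\Big)^{\frac{4-d}{2\kappa+4-d}}
\quad(d=2,3),\qquad\quad
\delta_L:=(\log L)^{-1/\kappa}\quad(d=4).
\]
By $\gamma_\La(\cdot|Y)$ we denote the Gibbs distribution in $\La$ with boundary
condition $Y$, see Section \ref{secgibbs}.

\begin{thm}\label{thmmain}
Let $U$ be a regular hard-core potential, let $z>0$, let the noise be of type
(G) or (P), and let $\CC\subset\W$ be compact. There are constants $C,c,L_0>0$
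with the following properties.
\begin{enumerate}
\item[(a)] For $L\ge L_0$ there is an event $G_L$ with
$\PP(G_L)\ge1-e^{-c\log^2L}$ on which
\[
\gamma_{\La_L}\Big(\sup_{k\in\CC}|a_L(k)|>C\delta_L\,\Big|\,Y\Big)
\le e^{-L^{d-1}}\quad\text{for all boundary conditions }Y.
\]
\item[(b)] For $\PP$-almost every $\xi$, every Gibbs measure $\mu$ and
$\mu$-almost every $X$ we have $\sup_{k\in\CC}|a_L(k)|\le C\delta_L$ for all
large $L$, and
\[
\limsup_{n\to\infty}\sigma_n\big(B(k,L^{-2})\big)\le C\delta_L^2
\quad\text{for all }k\in\CC\text{ and }L\ge L_0 .
\]
\end{enumerate}
\end{thm}

Theorem \ref{thmhs} follows from (b) by exhausting $\W$ with countably many
compact sets. The boundary condition and the wave vector may depend on the
disorder, so crystals with random orientation or spacing are excluded too.

For smooth potentials the bounds are uniform in the temperature. We say that an
even function $U\in C^2(\R^d\setminus\{0\})$ is of \emph{Lennard-Jones type} if
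there are $s,s'>d$ and $C,c>0$ such that
\[
|U|+|x|^2|\nabla^2U|\le C\psi\ \text{ everywhere},\qquad
U\ge c\psi\ \text{ near }0,
\]
where $\psi(x):=|x|^{-s}$ for $|x|\le1$ and $\psi(x):=|x|^{-s'}$ for $|x|>1$.

\begin{thm}\label{thmlj}
Let $U$ be of Lennard-Jones type, let $\lambda\in\R$, let the noise be of type
(G), and let $\CC\subset\W$ be compact. On the torus $\R^d/N\Z^d$ let
$\av{\cdot}$ be the grand canonical expectation at inverse temperature $\beta$
for the energy $H(X)-\sum_{x\in X}(\lambda+V(x))$. There are $C$ and $N_0$ such
that for all $N\ge N_0$ and all $\beta\ge1$
\[
\E\Big\langle\max_{k\in\CC\cap(2\pi/N)\Z^d}|a_N(k)|\Big\rangle\le C\delta_N .
\]
The same bound holds if $\av{\cdot}$ is evaluation at any measurably chosen
ground state.
\end{thm}

The rates have the predicted form in dimensions three and four, but we do not
expect the exponents to be optimal. We make no claim about orientational
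order, about $d\ge5$, or about impurities which all have the same strength.

\section{Setting}\label{secset}

Until Section \ref{seclj}, $U$ is a regular hard-core potential. Constants
$C,c>0$ may change from line to line and depend only on $d,U,z,\ph,\nu$ and
$\CC$. We fix $R\ge1$ such that the open ball $B(0,R)$ contains $K$ and the
support of $\ph$.

\subsection{Gibbs measures}\label{secgibbs}

Let $\X$ be the set of all $X\subset\R^d$ whose points have mutual distances at
least $1$. For a bounded Borel set $D$ we write $\int_DdX$ for
$\sum_{n\ge0}\frac1{n!}\int_{D^n}dx_1\cdots dx_n$, with $X=\{x_1,\dots,x_n\}$.
Let
\[
H(X):=\sum_{i<j}U(x_i-x_j),\qquad W(X,Y):=\sum_{x\in X}\sum_{y\in Y}U(x-y).
\]
For $Y\in\X$ and an additional field $f$ with $|f|\le\|\ph\|_1$ we put
\[
Z_D(f|Y):=\int_DdX\,z^{\#X}
\exp\Big(-H(X)-W(X,Y\setminus D)+\sum_{x\in X}(V+f)(x)\Big)
\]
and $Z_D(f):=Z_D(f|\emptyset)$. Normalising the integrand for $f=0$ gives
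$\gamma_D(\cdot|Y)$. A Gibbs measure is a probability measure on $\X$ which has
these conditional distributions for all $D$. By (i) and (iii) the negative part
of $U$ satisfies
\begin{equation}\label{locstab}
\sum_{y\in X\setminus\{x\}}U^-(x-y)\le C\qquad\text{for }x\in X\in\X .
\end{equation}
We will use the smeared density $S_X(y):=\sum_{x\in X}\ph(x-y)$. It satisfies
$|S_X|\le C$ for $X\in\X$, and $\sum_{x\in X}V(x)=\xi(S_X)$ for finite $X$.

\subsection{Tori and cells}

We also work on tori $\T=\R^d/\LL$, where $\LL$ is a rotated copy of $N\Z^d$ and
$N$ is a large real number. The volume is $v:=N^d$, and $\LL^*$ is the set of all
$q$ with $q\cdot\LL\subset2\pi\Z$. The noise on $\T$ is defined as in (G) or (P),
and $U$ and $\ph$ are replaced by their periodisations. A configuration of finite
energy lifts to an element of $\X$. The partition function is $Z_\T(f)$.

Both $\R^d$ and $\T$ are divided into congruent cubic \emph{cells} $\Delta$ of
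side between $1/5$ and $1/4$. A configuration of finite energy has at most one
particle in each cell.

\subsection{The noise}

We regard $\xi$ as a random distribution.

\begin{lem}\label{lenoise}
(a) If $x_1,\dots,x_n$ lie in distinct cells, then $\E e^{\sum_jV(x_j)}\le C^n$.

(b) There are random variables $\zeta_\Delta$ with $\E\zeta_\Delta^2\le C$ such
that $|\xi(g)|\le\zeta_\Delta\|g\|_{C^d}$ for all smooth $g$ supported within
distance $R+1$ of $\Delta$. In case (G),
$\|\zeta_\Delta\|_{L^p(\PP)}\le C\sqrt p$ for $p\ge2$.
\end{lem}

\subsection{Partition functions}

\begin{lem}\label{ledec}
Let $D$ be a bounded Borel set with boundary condition $Y\in\X$, or a torus with
$Y=\emptyset$. Let $Q_1,\dots,Q_J\subset D$ be cubes of side $L\ge1$ at distance
more than $R$ from each other, from the complement of $D$, and on a torus from
their own periodic copies. Let $n'$ be the number of cells meeting
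$D':=D\setminus\bigcup_jQ_j$. Then
\[
-CJL^{d-1}\le\log Z_D(f|Y)-\sum_j\log Z_{Q_j}(f)\le CJL^{d-1}+B,
\]
where $B\ge0$ is a random variable which does not depend on $f$ or $Y$ and
satisfies $\E e^B\le e^{Cn'}$.
\end{lem}

\begin{lem}\label{leconc}
If $Q$ is a cube of side at most $L$, where $L\ge1$, and $F:=\log Z_Q(f)$, then
$\PP(|F-\E F|>t)\le2e^{-ct^2/L^d}$ for $0\le t\le L^d$.
\end{lem}

\section{Proof of the lemmas from Section \ref{secset}}\label{secsetpf}

\subsection{Bounds on the noise: Lemma \ref{lenoise}}

The function $g:=\sum_j\ph(x_j-\cdot)$ is bounded by $C$, and its support has
volume at most $Cn$. The quantity $\log\E e^{\xi(g)}$ equals $\frac12\int g^2$ in
case (G) and $\iint(e^{\omega g(y)}-1)\,dy\,\nu(d\omega)$ in case (P). Both are at
most $Cn$, which gives (a).

For (b) in case (P), take the total variation of $\xi$ on the
$(R+1)$-neighbourhood of $\Delta$. In case (G), let $\chi$ be a smooth cutoff
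which equals $1$ on this neighbourhood and is supported in a cube of fixed size,
and let $(e_n)_{n\in\Z^d}$ be the Fourier basis of that cube. Expanding $g$ and
using the Cauchy-Schwarz inequality, we see that
$\zeta_\Delta^2:=C\sum_n(1+|n|)^{-2d}|\xi(\chi e_n)|^2$ will do. The moment
bounds hold because the $\xi(\chi e_n)$ are Gaussian with bounded variance.

\subsection{Decoupling of cubes: Lemma \ref{ledec}}

Consider a configuration of finite energy. By (iii), a particle of $Q_j$ at
distance $r$ from $\partial Q_j$ has an interaction of modulus at most
$C(1+r)^{-1-\epsilon_0}$ with the other cubes, the periodic copies and
$Y\setminus D$. These terms add up to at most $CJL^{d-1}$. Restricting the
integral to configurations without particles in $D'$ gives the lower bound.

For the upper bound, \eqref{locstab} shows that the energy terms involving a
particle in $D'$ add up to at least $-C\#(X\cap D')$. Each cell holds at most one
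particle, so integration over $X\cap D'$ contributes at most
\[
e^B:=\prod_{\Delta\cap D'\ne\emptyset}\Big(1+C\int_\Delta e^{V(x)}dx\Big).
\]
Expanding the product and applying Lemma \ref{lenoise}(a) gives
$\E e^B\le e^{Cn'}$.

\subsection{Concentration: Lemma \ref{leconc}}

In case (G) we have
$|F(\xi+g)-F(\xi)|\le\sup_X|\int gS_X|\le CL^{d/2}\|g\|_2$, and the claim is the
Gaussian concentration inequality for Lipschitz functions.

In case (P) we use the following inequality of L.~Wu \cite{W}. Suppose that
adding one point changes a Poisson functional $F$ by at most $b$, and that the
squared change has integral at most $\alpha^2$ against the intensity measure. Then
$\PP(F-\E F>t)\le\exp(-\frac t{2b}\log(1+bt/\alpha^2))$. Here an additional
impurity changes $F$ by at most $C$, and not at all if its distance from $Q$
exceeds $R$. So we may apply the inequality to $\pm F$ with $b=C$ and
$\alpha^2=CL^d$.

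\section{Proof of Theorem \ref{thmmain}: Main steps}\label{secmain}

\subsection{A weak periodic field}

For $k\in\CC$ and $\alpha\in\R$ let
\[
f_{k,\alpha}(x):=\mathrm{Re}\big(e^{-i\alpha}\hat\ph(k)e^{ik\cdot x}\big),\qquad
M_{k,\alpha}(X):=\sum_{x\in X}f_{k,\alpha}(x)
=\int\cos(k\cdot y-\alpha)S_X(y)\,dy .
\]
Up to and including Section \ref{secm} we fix $k\in\CC$, a torus with
$k\in\LL^*$, and $0<h\le h_0$. The constant $h_0$ is small, and in particular
$h_0^{1/4}<\min(1,|k|)$ for all $k\in\CC$. Let $\av{\cdot}=\av{\cdot}^\xi$ be the
Gibbs expectation belonging to $Z_\T(hf_{k,0})$, and let $\av{\cdot\,;\cdot}$ be
the covariance. Our first aim is to bound
\[
m:=v^{-1}\E\av{M_{k,0}} .
\]
The deformations will have wave vectors in
\[
\QQ:=\{q\in\LL^*:\ 0<|q|\le h^{1/4},\ |q\cdot k|\le|q||k|/2\}.
\]

\subsection{Shearing the noise}

Fix $q\in\QQ$. Let $e$ be the unit vector along the projection of $k$ onto
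$q^\perp$, so that $e\cdot q=0$ and $e\cdot k\ge|k|/2$. We put
\[
u(y):=e\cos(q\cdot y),\qquad T_t(y):=y+tu(y),\qquad\xi_t(g):=\xi(g\circ T_t).
\]
Since $e\cdot q=0$, the map $T_t$ is a volume-preserving diffeomorphism of $\T$
with inverse $T_{-t}$. Hence $\xi_t$ has the same law as $\xi$, for both types
of noise.

\subsection{The deformed translation}

The particles cannot be moved by $T_t$, since hard cores might then overlap. Let
$K_\theta$ be the closed $\theta$-neighbourhood of $K$. We call two particles
$x_i,x_j$ \emph{neighbours} if $x_i-x_j\in K_{2\theta}$ modulo $\LL$. Let $n_i$ be
the number of particles in the connected component of $x_i$ in this graph.

\begin{lem}\label{leclus}
There is $\theta\in(0,1)$, independent of $\T$, $k$ and $h$, such that
$\E\av{\sum_in_i^4}\le Cv$.
\end{lem}

We fix this $\theta$ and an even smooth function $p:\R^d\to[0,1]$ which equals
$1$ on $K_\theta$ and is supported in $K_{2\theta}$. Given
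$X=(x_1,\dots,x_n)\in\T^n$, declare each bond $ij$ open with probability
$p(x_i-x_j)$, independently. Let $C_i$ be the open cluster of $i$, and let
$\mathrm{E}_X$ be the expectation over the bonds. We define
\[
w_i(X):=\mathrm{E}_X\Big[\frac1{\#C_i}\sum_{j\in C_i}u(x_j)\Big],\qquad
\Phi_t(X):=\big(x_i+tw_i(X)\big)_{1\le i\le n}.
\]

\begin{lem}\label{lew}
The field $w$ is smooth on $\T^n$, $|w_i|\le1$, and $w_i=w_j$ whenever
$x_i-x_j\in K_\theta$. If $H(X)<\infty$, then
\begin{equation}\label{wbound}
|w_i-u(x_i)|\le C|q|n_i,\qquad
\sum_{i,l}|\nabla_{x_l}w_i|^2\le C|q|^2\sum_in_i^3 .
\end{equation}
\end{lem}

Only $n\le Cv$ is relevant. Hence there is $t_0\in(0,\theta/4)$, which may depend
on the torus, such that $\Phi_t$ is a diffeomorphism for $|t|\le t_0$. It does not
change differences $x_i-x_j$ in $K_\theta$, and it keeps all other differences
outside $K_{\theta/2}$. So it maps configurations of finite energy to
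configurations of finite energy. On these, the logarithmic change of weight is
\[
\begin{split}
D_t:={}&\log\det(1+t\nabla w)-\big[H(\Phi_tX)-H(X)\big]\\
&+\big[\xi_t(S_{\Phi_tX})-\xi(S_X)\big]
+h\big[M_{k,0}(\Phi_tX)-M_{k,0}(X)\big].
\end{split}
\]

\begin{lem}\label{lecost}
If $t_0$ is small enough, then $D_t$ is $C^2$ in $|t|\le t_0$, and $|D_t''|$ is
bounded by an integrable function of $\xi$ alone. Moreover
$\E\av{|D_0''|}\le C(|q|^2+h)v$.
\end{lem}

\subsection{Two bounds on the susceptibility}

We measure the density with the help of a measure $\eta$. In case (G), $\eta$ is
Lebesgue measure and we set $\ep:=1$. In case (P) we use the weakest impurities as
probes. Fix a probability density $b\in C_c^\infty((0,1))$. For
$0<\ep\le\min(1,\omega_0)$, to be chosen later, let
\[
b_\ep(\omega):=\ep^{-1}b(\omega/\ep),\qquad
\eta:=\sum_{y:\,0<\omega_y<\ep}\frac{b_\ep(\omega_y)}{\nu'(\omega_y)}\,\delta_y .
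\]
In both cases we define
\[
g_q(y):=\sin((k+q)\cdot y),\qquad A(\xi,X):=\int g_qS_X\,d\eta,
\]
\[
\chi_q:=v^{-1}\E\av{A;A},\qquad
\rho_q:=v^{-1}\E\Big\langle\frac d{dt}\Big|_{t=0}A(\xi_t,\Phi_tX)\Big\rangle .
\]
Comparing the forward and the backward deformation gives a Bogoliubov inequality.

\begin{lem}\label{lebog}
For $q\in\QQ$ we have $\rho_q^2\le C(|q|^2+h)\chi_q$.
\end{lem}

\begin{lem}\label{leresp}
For $q\in\QQ$ we have $|\rho_q-\frac12(e\cdot k)m|\le C|q|\ep^{-1/2}+C\ep$. In
case (G) the last term is absent.
\end{lem}

The bound in the opposite direction is due to the randomness of $V$.

\begin{lem}\label{lesum}
We have $\sum_{q\in\QQ}\chi_q^2\le C\ep^{-3}v$.
\end{lem}

\subsection{The induced amplitude}\label{secm}

Let $I(h):=h^{(d-4)/2}$ for $d\le3$ and $I(h):=\log(1/h)$ for $d=4$. We claim that,
for a large constant $C_1$,
\begin{equation}\label{mbound}
m\le CI(h)^{-1/\kappa}\qquad\text{if }C_1N^{-2}\le h\le h_0 .
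\end{equation}
We may assume $m>0$, and we know that $m\le C$. In case (P) we choose $\ep:=cm$,
with $c$ so small that $\ep$ is allowed and the last term in Lemma \ref{leresp} is
at most $|k|m/16$. In both cases we then have
\[
\rho_q\ge\tfrac3{16}|k|m-Ch^{1/4}\ep^{-1/2}\qquad(q\in\QQ).
\]
If the subtracted term exceeds $|k|m/16$, then $m\le Ch^{1/4}$ in case (G) and
$m\le Ch^{1/6}$ in case (P). As $I(h)\le1/h$, this implies \eqref{mbound}.

Otherwise $\rho_q\ge cm$ for all $q\in\QQ$, and Lemmas \ref{lebog} and \ref{lesum}
give
\[
m^4\,\frac1v\sum_{q\in\QQ}\frac1{(|q|^2+h)^2}\le C\ep^{-3}.
\]
For $h^{1/2}\le r\le h^{1/4}/2$, the shell $r<|q|\le2r$ contains at least $cvr^d$
points of $\QQ$, because $rN\ge\sqrt{C_1}$. Summing over dyadic shells we obtain
$m^4I(h)\le C\ep^{-3}$. This is $m^\kappa I(h)\le C$, and \eqref{mbound} is proved.

\subsection{Final steps of the proof}

Let $L$ be large. We put $s_L:=L^{d-1}\log L$ and
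\begin{equation}\label{hchoice}
h:=\Big(\frac{\log L}L\Big)^{\frac{2\kappa}{2\kappa+4-d}}\quad(d\le3),\qquad
h:=L^{-1/2}\quad(d=4).
\end{equation}
This choice ensures
\begin{equation}\label{balance}
I(h)^{-1/\kappa}+\frac{s_L}{hL^d}\le C\delta_L .
\end{equation}
Let $Q$ be the centred cube of side $L-2R-2$, and let $F_0:=\log Z_Q(0)$ and
$F_{k,\alpha}:=\log Z_Q(hf_{k,\alpha})$. The estimate \eqref{mbound} carries over
to this cube as follows.

\begin{lem}\label{lebox}
For all $k\in\CC$ and $\alpha\in\R$ we have $\E(F_{k,\alpha}-F_0)\le ChL^d\delta_L$.
\end{lem}

\noindent\emph{Part (a).}
Choose an $L^{-2}$-net of $\CC$ with at most $CL^{2d}$ points. Let $k$ run through
this net and $\alpha$ through $\{0,\pi/2,\pi,3\pi/2\}$. Let $B$ be the variable of
Lemma \ref{ledec} for $D=\La_L$ and the single cube $Q$, so that $n'\le CL^{d-1}$.
We define $G_L$ as the event that $B\le s_L$ and that $F_0$ and all these
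$F_{k,\alpha}$ are within $s_L$ of their means. By Lemmas \ref{ledec} and
\ref{leconc},
\[
\PP(G_L^c)\le e^{CL^{d-1}-s_L}+CL^{2d}e^{-cL^{d-2}\log^2L}\le e^{-c\log^2L}.
\]
On $G_L$, Lemmas \ref{ledec} and \ref{lebox} and \eqref{balance} give, for every
$Y\in\X$,
\[
\int e^{hM_{k,\alpha}}\,d\gamma_{\La_L}(\cdot|Y)
=\frac{Z_{\La_L}(hf_{k,\alpha}|Y)}{Z_{\La_L}(0|Y)}\le e^{ChL^d\delta_L}.
\]
By Markov's inequality and \eqref{balance} there is a constant $C_2$ such that
$\gamma_{\La_L}(M_{k,\alpha}>C_2L^d\delta_L\,|\,Y)\le e^{-s_L}$. The union of these
events has probability at most $CL^{2d}e^{-s_L}\le e^{-L^{d-1}}$. Outside the union
we have
\[
|\hat\ph(k)a_L(k)|\le\sqrt2\,L^{-d}\max_\alpha M_{k,\alpha}\le C\delta_L
\]
on the net. As $|\hat\ph|\ge c$ on $\CC$ and $a_L$ has Lipschitz constant at most
$CL$, part (a) follows.

\medskip\noindent\emph{Part (b).}
The first assertion follows from (a) and the Borel-Cantelli lemma, applied first
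to $\PP$ and then to $\mu$.

For the second, fix $L\ge L_0$ and consider the boxes $\La_L+Lj$, $j\in\Z^d$. Let
$b_j$ be the value of $\sup_\CC|a_L|$ for the configuration $X-Lj$. We call $j$ good
if the corresponding translate of $G_L$ occurs. By the ergodic theorem, $\PP$-almost
surely the other indices have density at most $e^{-c\log^2L}$. Fix such a $\xi$ and a
Gibbs measure $\mu$. For good $j$ the event $\{b_j>C\delta_L\}$ has conditional
probability at most $e^{-L^{d-1}}$ given the configuration outside its box. These
events are therefore dominated by independent ones, and $\mu$-almost surely they
occur with upper density at most $e^{-L^{d-1}}$. Since $b_j\le C$, the averages of
$b_j^2$ over large cubes have upper limit at most $C\delta_L^2$.

Now let $r:=L^{-2}$. Choose $g\in C_c^\infty(\R^d)$ with $|\hat g|\ge1$ on the unit
ball. By Plancherel's theorem, for $k\in\CC$,
\[
\sigma_n(B(k,r))\le Cn^{-d}\int|P(y)|^2dy,\qquad
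P(y):=r^d\sum_{x\in X\cap\La_n}e^{ik\cdot x}g(r(y-x)).
\]
For $x$ in the box $j$ we replace $g(r(y-x))$ by $g(r(y-Lj))$, with an error of at
most $CLr$. This gives
\[
|P(y)|\le C(Lr)^d\sum_{j:\,|y-Lj|\le C/r}(b_j+Lr).
\]
Here only boxes meeting $\La_n$ occur, and for the $O(n^{d-1})$ boxes cut by
$\partial\La_n$ we read $b_j$ as $C$. The sum has at most $C(Lr)^{-d}$ terms, so the
Cauchy-Schwarz inequality yields $\int|P|^2\le CL^d\sum_j(b_j^2+L^2r^2)$. As
$Lr=1/L\le\delta_L$, the assertion follows when $n\to\infty$.

\section{Proof of the lemmas from Section \ref{secmain}}\label{secmainpf}

\subsection{Cluster bounds: Lemma \ref{leclus}}

Let $P_\ell(X)$ be the number of sequences $x_0,\dots,x_\ell$ of distinct particles in
which consecutive ones are neighbours. By \eqref{locstab}, inserting $\ell+1$
particles into a configuration lowers its energy $H$ by at most $C(\ell+1)$. Hence
\[
\av{P_\ell}\le C^{\ell+1}\int dx_0\cdots dx_\ell\;
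1_{\{H(x_0,\dots,x_\ell)<\infty\}}\,e^{\sum_jV(x_j)}
\prod_{j=1}^\ell1_{K_{2\theta}}(x_j-x_{j-1}).
\]
Let $c_\theta$ be the volume of $K_{2\theta}\setminus\{U=\infty\}$. Lemma
\ref{lenoise}(a) gives $\E\av{P_\ell}\le vC_0^{\ell+1}c_\theta^\ell$, where $C_0$ does
not depend on $\theta$. By (ii) we have $c_\theta\to0$ as $\theta\to0$, and we choose
$\theta$ such that $C_0c_\theta\le1/2$.

If the longest such sequence starting at $x_i$ has $\ell$ steps, then the component of
$x_i$ lies within distance $C\ell$ of $x_i$, and the hard core gives
$n_i\le C(1+\ell)^d$. Thus $\sum_in_i^4\le C\sum_{\ell\ge0}(1+\ell)^{4d}P_\ell$, and the
right hand side has expectation at most $Cv$.

\subsection{Properties of the deformed translation: Lemma \ref{lew}}

The vector $w_i$ is a polynomial in the quantities $p(x_l-x_j)$ and $u(x_j)$, so it is
smooth. It is a convex combination of values of $u$, so $|w_i|\le1$. If
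$x_i-x_j\in K_\theta$, the bond $ij$ is surely open, so $C_i=C_j$ and $w_i=w_j$.

The cluster $C_i$ is contained in the component of $x_i$. This component has diameter at
most $Cn_i$, so $u$ varies on it by at most $C|q|n_i$. This proves the first bound in
\eqref{wbound}.

For the second, note that $w_i$ depends on $x_l$ in two ways. The dependence through
$u(x_l)$ contributes at most $C|q|$ to $\nabla_{x_l}w_i$. The dependence through
$p(x_l-x_j)$ contributes $\nabla p(x_l-x_j)$ times the difference between the values of
$w_i$ with the bond $lj$ forced open and forced closed. This term vanishes unless $x_j$
is one of the at most $C$ neighbours of $x_l$. In that case both values are averages of
$u$ over the component of $x_i$, so they differ by at most $C|q|n_i$. All contributions
vanish if $x_l$ is outside that component. So for each $i$ there are at most $n_i$ indices
$l$ with $\nabla_{x_l}w_i\ne0$, and for these $|\nabla_{x_l}w_i|\le C|q|n_i$.

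\subsection{Cost of the deformation: Lemma \ref{lecost}}

We take the four terms of $D_t$ in turn. The second derivative of the first one at $0$ is
$-\mathrm{tr}\,(\nabla w)^2$. By \eqref{wbound} its modulus is at most $C|q|^2\sum_in_i^3$.

In the second term only the differences $x=x_i-x_j+\tau$, $\tau\in\LL$, with
$x\notin K_\theta$ contribute, each one $-\nabla^2U(x)[w_i-w_j,w_i-w_j]$. By \eqref{wbound},
$|w_i-w_j|\le C|q|(|x|+n_i+n_j)$. By (ii) and (iii),
$|\nabla^2U(x)|\le C(1+|x|)^{-d-2-\epsilon_0}$ outside $K_{\theta/2}$. As the lifted
configuration belongs to $\X$, the total is at most $C|q|^2\sum_in_i^2$ in modulus.

For the third term we write
\[
\xi_t(S_{\Phi_tX})=\sum_i\xi\Big(y\mapsto\ph\big(x_i-y+t(w_i-u(y))\big)\Big).
\]
For $|y-x_i|\le R+1$, the function $w_i-u(y)$ and its derivatives in $y$ are bounded by
$C|q|n_i$. So the second $t$-derivative of the $i$-th test function has $C^d$-norm at most
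$C|q|^2n_i^2$ at $t=0$. By Lemma \ref{lenoise}(b) the contribution is at most
$C|q|^2(\sum_\Delta\zeta_\Delta^2+\sum_in_i^4)$.

The fourth term contributes at most $Ch\#X\le Chv$. Lemmas \ref{lenoise} and \ref{leclus}
now give the bound on $\E\av{|D_0''|}$. The same formulas show that $D_t$ is $C^2$ for small
$t$, with $|D_t''|\le C_\T(1+\sum_\Delta\zeta_\Delta)$ for a constant $C_\T$ depending on the
torus.

\subsection{Bogoliubov inequality: Lemma \ref{lebog}}

Let $F(\xi,s):=\log Z_\T(hf_{k,0})+\log\av{e^{sA}}$, both terms being computed with the noise
$\xi$, and let $A_t:=A(\xi_t,\Phi_tX)$. In the integral defining $F(\xi_t,ts)$ we substitute
$\Phi_tX$ for the configuration. Jensen's inequality gives
\[
F(\xi_t,ts)-F(\xi,0)\ge\log\av{e^{D_t+tsA_t}}^\xi\ge\av{D_t+tsA_t}^\xi .
\]
We add the same inequality for $-t$ and take expectations. Since $\xi_{\pm t}$ have the law
of $\xi$,
\[
\E\big[\log\av{e^{tsA}}+\log\av{e^{-tsA}}\big]
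\ge\E\av{D_t+D_{-t}}+ts\,\E\av{A_t-A_{-t}}.
\]
We divide by $t^2$ and let $t\to0$. Dominated convergence applies by Lemma \ref{lecost} and
because $|A_t|+|A_t'|\le C_\T\,\eta(\T)$, which is square integrable. As $D_0=0$, we obtain
\[
s^2\chi_q\ge-C(|q|^2+h)+2s\rho_q\qquad\text{for all }s\in\R .
\]
The discriminant of this quadratic inequality is nonpositive, which is the claim.

\subsection{Response of the probe: Lemma \ref{leresp}}

The measure $\eta$ belonging to $\xi_t$ is the image of $\eta$ under $T_t$. Hence
\[
A_0'=\int(u\cdot\nabla g_q)S_X\,d\eta
+\int g_q(y)\sum_i\nabla\ph(x_i-y)\cdot(w_i-u(y))\,\eta(dy).
\]
The second integral is at most $C|q|\sum_in_i\,\eta(B(x_i,R))$ in modulus. The $\eta$-measure
of the $R$-neighbourhood of a cell has second moment at most $C/\ep$. By the Cauchy-Schwarz
inequality and Lemma \ref{leclus}, this integral contributes at most $C|q|\ep^{-1/2}$ to
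$\rho_q$.

The first integral has expectation $\int(u\cdot\nabla g_q)(y)\,\E\Psi_y\,dy$, where
\begin{equation}\label{psi}
\Psi_y(\xi):=\av{S_X(y)}^\xi\ \text{ in case (G)},\qquad
\Psi_y(\xi):=\int b_\ep(\omega)\av{S_X(y)}^{\xi+\omega\delta_y}d\omega\ \text{ in case (P)}.
\end{equation}
In case (P) this follows from the Mecke formula \cite[Ch.~4]{LP},
\[
\E\sum_yG(y,\omega_y,\xi)=\iint\E G(y,\omega,\xi+\omega\delta_y)\,dy\,\nu(d\omega).
\]
The $\omega$-derivative of $\av{S_X(y)}^{\xi+\omega\delta_y}$ is a variance of $S_X(y)$, hence
bounded. So in case (P) we may replace $\Psi_y$ by $\av{S_X(y)}$, with an error of at most
$C\ep$. Finally,
\[
u\cdot\nabla g_q=\tfrac12(e\cdot k)\big[\cos(k\cdot y)+\cos((k+2q)\cdot y)\big].
\]
The first cosine contributes $\frac12(e\cdot k)m$. The function $y\mapsto\E\av{S_X(y)}$ is
invariant under translations orthogonal to $k$. As $q$ is not parallel to $k$, one such
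translation changes the sign of the second cosine, which therefore contributes nothing.

\subsection{Square summability: Lemma \ref{lesum}}

In case (G) let $\Gamma(y,y'):=\E\av{S_X(y);S_X(y')}$. Then $v\chi_q=(g_q,\Gamma g_q)$, where we
regard $\Gamma$ as an operator on $L^2(\T)$. Gaussian integration by parts gives, for
$g\in L^2(\T)$,
\[
|\Gamma g(y)|=|\E[\Psi_y\,\xi(g)]|\le C\|g\|_2 .
\]

In case (P), $\av{A;A}$ is a double sum over impurities. The diagonal terms have expectation at
most $Cv\int b_\ep^2/\nu'\le Cv/\ep$. For the others we apply the Mecke formula twice and find
$|v\chi_q-(g_q,\Gamma g_q)|\le Cv/\ep$, where now
\[
\begin{split}
\Gamma(y,y')&:=\iint b_\ep(\omega)b_\ep(\omega')\,
\E\av{S_X(y);S_X(y')}^{\xi+\omega\delta_y+\omega'\delta_{y'}}d\omega\,d\omega'\\
&=\int b_\ep(\omega')\,\partial_{\omega'}\E\Psi_y(\xi+\omega'\delta_{y'})\,d\omega'
=-\int b_\ep'(\omega')\,\E\Psi_y(\xi+\omega'\delta_{y'})\,d\omega' .
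\end{split}
\]
One more application of the Mecke formula shows that
\[
\Gamma g(y)=-\E\Big[\Psi_y\sum_{y':\,0<\omega_{y'}<\ep}
g(y')\frac{b_\ep'(\omega_{y'})}{\nu'(\omega_{y'})}\Big].
\]
The sum has mean zero, since $\int b_\ep'=0$, and its variance is
$\|g\|_2^2\int(b_\ep')^2/\nu'\le C\ep^{-3}\|g\|_2^2$. Moreover $|\Psi_y|\le C$.

In both cases we conclude that $\|\Gamma(y,\cdot)\|_2^2\le C\ep^{-3}$. So the squared
Hilbert-Schmidt norm of $\Gamma$ is at most $C\ep^{-3}v$. The functions $\sqrt{2/v}\,g_q$,
$q\in\QQ$, are orthonormal because $|q|<|k|$. Hence
$\sum_q(g_q,\Gamma g_q)^2/v^2\le C\ep^{-3}v$. As $\#\QQ\le Cv$, the diagonal terms in case (P) add
at most $C\ep^{-2}v$.

\subsection{From the torus to a cube: Lemma \ref{lebox}}

We take a torus with one axis parallel to $k$ and with $N$ a multiple of $2\pi/|k|$, so that
$k\in\LL^*$. We will let $N\to\infty$ with $L$ fixed.

Move each point of the grid $(L+4\pi/|k|)\Z^d$ by at most $2\pi/|k|$ in direction $k$, to a point
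$\tau$ with $k\cdot\tau\equiv-\alpha$ modulo $2\pi$. The cubes $Q+\tau$ are at mutual distance more
than $R$. We keep those which lie in a fixed fundamental cube of $\T$, at distance more than $R$ from
its boundary. Their number $J$ satisfies $v/J\to(L+4\pi/|k|)^d\le CL^d$, and the rest of the torus
meets at most $CJL^{d-1}+o(v)$ cells.

By the choice of $\tau$ we have $f_{k,0}(\cdot+\tau)=f_{k,\alpha}$, so $\log Z_{Q+\tau}(hf_{k,0})$ has
the law of $F_{k,\alpha}$. Applying Lemma \ref{ledec} with and without the field gives
\[
J\,\E(F_{k,\alpha}-F_0)\le\E\log\frac{Z_\T(hf_{k,0})}{Z_\T(0)}+CJL^{d-1}+o(v).
\]
By convexity in $h$, the expectation on the right is at most $hvm$. We insert \eqref{mbound}, divide by
$J$ and let $N\to\infty$. The result is $ChL^dI(h)^{-1/\kappa}+CL^{d-1}$, and \eqref{balance} finishes
the proof.

\section{Proof of Theorem \ref{thmlj}}\label{seclj}

In this section constants may depend on $\lambda$, but not on $\beta$. The hard core is replaced by an
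energy estimate.

\subsection{Energy estimate}

Let $n_\Delta$ be the number of particles in the cell $\Delta$, let $H_\psi$ be the energy for the pair
potential $\psi$, and put
\[
\Theta(X):=H_\psi(X)+\sum_\Delta n_\Delta^2,\qquad\Xi:=\sum_\Delta(1+\zeta_\Delta^2).
\]
We have $U\ge c\psi-C\min(\psi,1)$, so $H\ge cH_\psi-C\sum n_\Delta^2$. Subdividing the cells into cubes
of side $\ell$ and counting the pairs within these cubes gives
$H_\psi\ge c\ell^{d-s}\sum n_\Delta^2-C\ell^{-s}\#X$. As $s>d$, a small $\ell$ yields
$H\ge c\Theta-C\#X$. For a field $f$ with $|f|\le2\|\ph\|_1$, Lemma \ref{lenoise}(b) then implies
\[
\HH(X):=H(X)-\sum_{x\in X}(\lambda+V+f)(x)
\ge c\Theta-C\sum_\Delta n_\Delta(1+\zeta_\Delta)\ge c\Theta-C\Xi .
\]
The partition function for the weight $e^{-\beta\HH}$ is at least $1$. Hence
$e^{\beta\av{\HH}}\le\av{e^{\beta\HH}}\le\int_\T dX=e^v$, and since $\beta\ge1$,
\begin{equation}\label{theta}
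\av{\Theta}\le C\Xi,\qquad\E\av{\Theta}\le Cv .
\end{equation}

\subsection{The induced amplitude}

We repeat the argument for \eqref{mbound} with $f=hf_{k,0}$ and $w_i:=u(x_i)$. Now $\Phi_t$ has Jacobian
$1$, and the other terms of $D_t$ carry a factor $\beta$. For $|t|\le1/2$ every distance changes by a
factor between $1/2$ and $3/2$. The computation for Lemma \ref{lecost} thus gives
\[
|D_t''|\le C\beta(|q|^2+h)(\Theta+\Xi).
\]
For $|s|\le1$ the term $sA$ amounts to adding a field bounded by $\|\ph\|_1$. So by \eqref{theta} the
second derivative of $s\mapsto\log\av{e^{sA}}$ is at most $Cv\Xi$ there. Also $|A_t'|\le C\#X$. These
bounds justify the limit in the proof of Lemma \ref{lebog}, and we obtain
\[
\rho_q^2\le C\beta(|q|^2+h)\chi_q .
\]
Lemma \ref{leresp} holds as before, as its error term is at most $C|q|\,\E\av{\#X}/v\le C|q|$. In the
proof of Lemma \ref{lesum} we now have $\beta\,\Gamma g(y)=\E[\Psi_y\xi(g)]$, so
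\[
\beta^2\sum_{q\in\QQ}\chi_q^2\le C\,\E\Big\langle\int S_X^2\Big\rangle\le Cv .
\]
The factors $\beta$ cancel in Section \ref{secm}. Hence \eqref{mbound} holds with $\kappa=4$, uniformly in
$\beta\ge1$.

\subsection{Final steps of the proof}

Choose $h$ as in \eqref{hchoice} with $L=N$. Let $F_{k,\alpha}$ and $F_0$ now be the logarithms of the
partition functions on the torus with the fields $hf_{k,\alpha}$ and $0$. Here $k\in\CC\cap\LL^*$ and
$\alpha\in\{0,\pi/2,\pi,3\pi/2\}$, so there are at most $Cv$ pairs $(k,\alpha)$. By translation,
$\E F_{k,\alpha}$ does not depend on $\alpha$. Convexity and \eqref{mbound} give
$\E(F_{k,\alpha}-F_0)\le C\beta hv\,I(h)^{-1/4}$.

For the fluctuations we use the Gaussian inequality
$\|F-\E F\|_{L^p}\le C\sqrt p\,\big\|\,\|\nabla F\|_2\big\|_{L^p}$, $p\ge2$, of B.~Maurey and G.~Pisier
\cite{P}. In our case $\nabla F=\beta\av{S_X}$, and $\|\nabla F\|_2^2\le C\beta^2\Xi$ by \eqref{theta}. So
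Lemma \ref{lenoise}(b) gives $\|F-\E F\|_{L^p}\le C\beta p\sqrt v$. With $p=\log N$, the largest of the
$Cv$ deviations has expectation at most $C\beta\sqrt v\log N\le C\beta s_N$. By \eqref{balance},
\begin{equation}\label{ljfinal}
\E\max_{k,\alpha}\,(F_{k,\alpha}-F_0)^+\le C\beta hv\,\delta_N .
\end{equation}
Jensen's inequality gives
\[
\beta h\,\av{\max_{k,\alpha}M_{k,\alpha}}\le\log\sum_{k,\alpha}e^{F_{k,\alpha}-F_0}
\le\log(Cv)+\max_{k,\alpha}(F_{k,\alpha}-F_0).
\]
Since $|a_N(k)|\le Cv^{-1}\max_\alpha M_{k,\alpha}$, this proves the theorem for finite $\beta$.

As $\beta\to\infty$, each of $F_0/\beta$ and $F_{k,\alpha}/\beta$ tends to minus the infimum of the
corresponding energy. For a ground state $X$ at field $0$ we therefore have
$hM_{k,\alpha}(X)\le\lim_{\beta\to\infty}(F_{k,\alpha}-F_0)/\beta$. The last assertion of the theorem
follows from \eqref{ljfinal} and Fatou's lemma.

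\begin{thebibliography}{99}
\bibitem{AW} M.~Aizenman, J.~Wehr, Rounding effects of quenched randomness on first-order phase
transitions, Commun. Math. Phys. 130 (1990), 489--528.
\bibitem{ACHP} I.~Ayuso Ventura, L.~Chiarini, T.~Helmuth, E.~Powell, Imry-Ma phenomenon for the hard-core
model on $\Z^2$, arXiv:2601.05798.
\bibitem{CGL} R.~Chitra, T.~Giamarchi, P.~Le Doussal, Disordered periodic systems at the upper critical
dimension, Phys. Rev. B 59 (1999), 4058.
\bibitem{DHP} P.~Dario, M.~Harel, R.~Peled, Quantitative disorder effects in low-dimensional spin systems,
Commun. Math. Phys. 405 (2024).
\bibitem{DHP2} P.~Dario, M.~Harel, R.~Peled, Random-field random surfaces, Probab. Theory Relat. Fields
186 (2023).
\bibitem{FP} J.~Fr\"ohlich, C.-E.~Pfister, On the absence of spontaneous symmetry breaking and of
crystalline ordering in two-dimensional systems, Commun. Math. Phys. 81 (1981), 277--298.
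\bibitem{GL} T.~Giamarchi, P.~Le Doussal, Elastic theory of flux lattices in the presence of weak disorder,
Phys. Rev. B 52 (1995), 1242.
\bibitem{IM} Y.~Imry, S.-K.~Ma, Random-field instability of the ordered state of continuous symmetry,
Phys. Rev. Lett. 35 (1975), 1399.
\bibitem{ISV} D.~Ioffe, S.~Shlosman, Y.~Velenik, 2D models of statistical physics with continuous symmetry:
the case of singular interactions, Commun. Math. Phys. 226 (2002), 433--454.
\bibitem{JKK} B.~Jahnel, D.~Kamecke, C.~K\"ulske, Lattice random-field Widom-Rowlinson models,
arXiv:2605.18744.
\bibitem{L} A.~I.~Larkin, Effect of inhomogeneities on the structure of the mixed state of superconductors,
Sov. Phys. JETP 31 (1970), 784.
\bibitem{LP} G.~Last, M.~Penrose, Lectures on the Poisson Process, Cambridge University Press, 2017.
\bibitem{M} N.~D.~Mermin, Crystalline order in two dimensions, Phys. Rev. 176 (1968), 250--254.
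\bibitem{P} G.~Pisier, Probabilistic methods in the geometry of Banach spaces, in: Probability and Analysis,
Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{R} T.~Richthammer, Translation-invariance of two-dimensional Gibbsian point processes,
Commun. Math. Phys. 274 (2007), 81--122.
\bibitem{SVBO} U.~Schulz, J.~Villain, E.~Br\'ezin, H.~Orland, Thermal fluctuations in some random field
models, J. Stat. Phys. 51 (1988), 1--27.
\bibitem{SS} M.~Schwartz, A.~Soffer, Exact inequality for random systems: application to random fields,
Phys. Rev. Lett. 55 (1985), 2499.
\bibitem{W} L.~Wu, A new modified logarithmic Sobolev inequality for Poisson point processes and several
applications, Probab. Theory Relat. Fields 118 (2000), 427--438.
\end{thebibliography}

\end{document}
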